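\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
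\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Whittaker functions and totally positive flags]{Whittaker functions of generic discrete series as integrals over totally positive flags}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a quasi-split real form of a simply connected semisimple group. We give an explicit formula for the lowest $K$-type Whittaker functions of every generic discrete series representation of $G$, and more generally of every generic representation in the fundamental series. The formula is an absolutely convergent Laplace integral over the totally positive flags fixed by the Cartan involution. Its integrand is a kernel function defined by a Gauss decomposition of $G_\C$.\\
A positive version of the Iwasawa decomposition shows that the Plancherel normalization of these functions is $\prod_{\alpha>0}\Gamma(\ip{\lambda}{\alpha^\vee})$. For the discrete series, this evaluates the archimedean period in the conjecture of Lapid and Mao in every rank.
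\end{abstract}

\maketitle

\section*{Introduction}

The Whittaker coefficient of a generic automorphic form factors into local Whittaker functions. At the unramified places these are given by the Casselman--Shalika formula. At a real place, the tempered representations that contribute to cohomology belong to the discrete series or, if there is none, to the fundamental series, and the relevant vectors lie in the lowest $K$-type. For $\SL(2,\R)$ the corresponding function is $y^{k/2}e^{-y}$, and its square norm is a gamma integral. The analogues of these two facts for other groups have been sought since Oda's work on $\Sp(4,\R)$ \cite{Oda}. The usual method solves a system of differential equations for one group at a time. For the generic discrete series of quasi-split simple groups it has, to our knowledge, not gone beyond real rank two.

Here we solve this problem uniformly in the group. We obtain
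\begin{itemize}
\item an integral formula with elementary integrand for the lowest $K$-type in the Whittaker model,
\item the exact normalization of these functions in $L^2(N\backslash G,\psi)$,
\item for the discrete series, the value of the local period in the Lapid--Mao conjecture.
\end{itemize}

The starting point is an idea of Frahm, \'Olafsson and {\O}rsted \cite{FOO}. For a Hermitian group they prove that $G\subseteq P^+K_\C N_\C$. They extend the inducing representation holomorphically to $N_\C$, and read off the lowest $K$-type of a holomorphic discrete series from the resulting kernel function. The same kernel can be written down for a generic discrete series. However, the base point of the bounded domain is now replaced by a compact subvariety $Z$ of the flag variety. If $\dim Z>0$, then $Z$ cannot lie in the open $N_\C$-orbit, which is affine, so the kernel has singularities on $Z$. We use total positivity to find a real cycle in $Z$ along which the kernel decays exponentially as it approaches them.

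\subsection*{A positive Iwasawa decomposition}

Let $G=NAK$ be a quasi-split real form of a simply connected semisimple group $G_\C$, with Cartan involution $\theta$. We write a generic unitary character of $N$ as $\psi=e^{-\chi}$, where $\chi:N_\C\to\C$ is a holomorphic homomorphism. It determines Lusztig's totally positive semigroups $N_{>0}$, $H_{>0}$ and $\Nb_{>0}$ in $G_\C$. Note that $N_{>0}$ is not contained in $G$: for $\SL(2,\R)$ it is a half of the imaginary axis. We regard $N_\C$ as the open cell of the flag variety, and we write $Z_{>0}$ for the set of $\theta$-fixed flags in $N_{>0}$. Let $c$ be the Cayley transform of the principal $\SL(2)$, and let $T_{>0}$ be the vector part of a maximal torus $T_\C$ of $K_\C$.

\begin{thmalph}[see Proposition~\ref{prop:cycle} and Theorem~\ref{thm:iwasawa}]\label{thm:A}
The set $Z_{>0}$ lies in a single closed $K_\C$-orbit $Z$. It is a manifold of real dimension $\dim_\C Z$ on which $\chi$ is positive and proper. There is a principal $T_{>0}$-bundle $K_{>0}\subseteq K_\C$ over $Z_{>0}\times Z_{>0}$ such that
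$$ N_\C\,A\,K_{>0}=N_\C\,\Nb_{>0}\,H_{>0}\,c, $$
with unique factors on both sides.
\end{thmalph}

\subsection*{Lowest $K$-types as Laplace integrals}

The representations $\pi_\lambda$ that we consider have parameters $\lambda=\lambda_0+i\nu$, where $\lambda_0$ is discrete and strictly dominant and $\nu$ is continuous (see Section~\ref{sec:series}). If $G$ has a compact Cartan subgroup, then $\nu=0$ and $\pi_\lambda$ is the generic discrete series representation with Harish-Chandra parameter $\lambda$. Let $(\tau,V)$ be the lowest $K$-type and $v_\mu$ a unit highest weight vector. To $n\in Z_{>0}$ we attach explicit elements $\kappa(n)\in H_{>0}$ and $k_n\in K_\C$, see \eqref{eq:kappa} and \eqref{eq:kn}. Let $\omega$ be the left-invariant form on $K_\C$ that comes from a volume element on the tangent space of $Z$ at its base point.

\begin{thmalph}[see Theorem~\ref{thm:formula} and Corollary~\ref{cor:nonzero}]\label{thm:B}
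The Whittaker functions of moderate growth in the lowest $K$-type of $\pi_\lambda$ are given, for $v\in V$ and $a\in A$, by the absolutely convergent integrals
$$ W_{\lambda,v}(a)=a^{\lambda+\rho}\int_{Z_{>0}}e^{-\chi(ana^{-1})}\,\kappa(n)^{i\nu/2}\,\ip{\tau(k_n)^{-1}v}{v_\mu}\;\omega(k_n^{-1}dk_n). $$
If $\nu=0$, the functional $v\mapsto W_{\lambda,v}(g)$ on $V$ is non-zero for every $g\in G$.
\end{thmalph}

This covers, for instance, the generic discrete series of $\Sp(2n,\R)$, $\SU(n,n)$, $\SU(n+1,n)$ and split $E_8$, and the generic tempered cohomological representations of $\SL(n,\R)$.

\subsection*{Norms and Whittaker periods}

The square of the integral in Theorem~\ref{thm:B} is an integral over $Z_{>0}\times Z_{>0}$. After integration over $A$, Theorem~\ref{thm:A} turns it into a product of Euler integrals. We state the outcome for the discrete series, with the measures fixed in Section~\ref{sec:measures}. The general fundamental series is treated in Theorem~\ref{thm:norm}.

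\begin{thmalph}[see Theorem~\ref{thm:norm} and Corollary~\ref{cor:period}]\label{thm:C}
Suppose that $G$ has a compact Cartan subgroup. For all $K$-finite vectors $v,v'$ of $\pi_\lambda$,
\begin{align*}
\int_{N\backslash G}|W_{\lambda,v}(g)|^2\,dg&=\frac{\|v\|^2}{\dim\tau}\prod_{\alpha>0}\Gamma(\ip{\lambda}{\alpha^\vee}),\\
\int_N\ip{\pi_\lambda(n)v}{v'}\,\overline{\psi(n)}\,dn&=\dim\tau\cdot\prod_{\alpha>0}\frac{2\pi}{\ip{\lambda}{\alpha^\vee}!}\cdot W_{\lambda,v}(1)\overline{W_{\lambda,v'}(1)}.
\end{align*}
\end{thmalph}

The second integral is the local factor in the conjecture of Lapid and Mao \cite{LM}. Up to explicit powers of $2$ and $\pi$, the product of factorials is $L(1,\pi_\lambda,\Ad)$.

\subsection*{Relation to other work}

Kostant \cite{Kos} and Vogan \cite{Vog} determined which representations are generic; see also \cite{AA}. Whittaker functions can be constructed in general as oscillatory integrals over $N$ \cite[Chapter 15]{Wal}. For the discrete series the integrand is then a matrix coefficient, which is usually not elementary. Yamashita \cite{Yam} characterized the lowest $K$-type by differential equations. These were solved for $\Sp(4,\R)$ in \cite{Oda,Mor}, for $\SU(2,1)$ in \cite{KO} and for $\SU(2,2)$ in \cite{HO}. For general linear groups there are lowest $K$-type formulas for principal series \cite{IM}, formulas for $\GL(4,\R)$ \cite{HIM}, and a recent approach by theta lifting \cite{CC}. The closest predecessor of Theorem~\ref{thm:C} known to us is due to Chen and Ichino \cite{CI}, who found the archimedean constant for $\mathrm{GSp}(4)$ by a global argument.

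Several ingredients have a history of their own. Integration over translates of $Z$ goes back to Schmid \cite{Sch}. Positive cycles were used for \emph{spherical principal series} by Givental \cite{Giv}, Gerasimov--Lebedev--Oblezin \cite{GLO} and Rietsch \cite{Rie}, and Lemma~\ref{lem:kappa} is known from that theory. In the same setting, \cite{OSZ} evaluates integrals of products of Whittaker functions by a positive change of variables. Involutions on totally positive sets are studied in \cite{Lus2}, and the proof of Theorem~\ref{thm:A} is inspired by the gluing of positive triples of flags in \cite{FG}. What we add is the use of the cycle $Z_{>0}$, the decomposition in Theorem~\ref{thm:A}, and Theorems~\ref{thm:B} and~\ref{thm:C}.

\subsection*{Structure of the paper}

Section~\ref{sec:prelim} fixes the real form and collects facts on total positivity. Theorem~\ref{thm:A} is proved in Section~\ref{sec:decomp}. Section~\ref{sec:series} describes the fundamental series in a way that allows us to pair it with the kernel. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Section~\ref{sec:whittaker}.

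\section{Quasi-split groups and total positivity}\label{sec:prelim}

This section sets up the notation. The signs are chosen so that the Cartan involution preserves total positivity.

\subsection{The real form}

Let $G_\C$ be a simply connected complex semisimple group with Chevalley generators $e_j,f_j$ $(j\in J)$. They determine a maximal torus $H_\C$, opposite maximal unipotent subgroups $N_\C$ and $\Nb_\C$, and simple roots $\alpha_j$. Let $\ell$ be the number of positive roots and $\rho$ their half sum. Put
$$ \Bb=H_\C\Nb_\C,\qquad \fh_\R=\sum_j\R\alpha_j^\vee,\qquad H_{>0}=\exp\fh_\R. $$

Fix an automorphism $\delta$ of the Dynkin diagram with $\delta^2=1$. Define an antiholomorphic involution $\sigma$ and a holomorphic involution $\theta$ of $G_\C$ by
$$ \sigma(e_j)=-e_{\delta j},\qquad\sigma(f_j)=-f_{\delta j},\qquad\theta(e_j)=f_{\delta j},\qquad\theta(f_j)=e_{\delta j}. $$
They commute, and $\sigma\theta$ defines the standard compact form. Hence $G=G_\C^\sigma$ is a quasi-split real form with Cartan involution $\theta$, and every quasi-split form arises in this way. The groups $G$, $K=G^\theta$ and $K_\C=G_\C^\theta$ are connected. With $N=N_\C\cap G$ and $A=H_{>0}\cap G$ we have $G=NAK$.

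Let $\chi:N_\C\to\C$ be the holomorphic homomorphism with $d\chi(e_j)=1$ for all $j$. Writing $n^*=\sigma(n)^{-1}$, we have $\chi(n^*)=\overline{\chi(n)}$. So $\psi=e^{-\chi}$ is a generic unitary character of $N$. Any other such character is conjugate to $\psi$ under an automorphism of $G$.

A \emph{Whittaker function} is a smooth function on $G$ with $W(ng)=\psi(n)W(g)$ for $n\in N$. We use the following form of multiplicity one (see \cite{Sha,Kos} and \cite[Chapters 11 and 15]{Wal}). Up to scalars, an irreducible $(\fg,K)$-module has at most one $(\fg,K)$-map into the Whittaker functions of moderate growth, and such a map extends continuously to the smooth vectors.

\subsection{The principal Cayley transform}

Write $\sum_{\alpha>0}\alpha^\vee=\sum_jr_j\alpha_j^\vee$. The elements $E=\sum_j\sqrt{r_j}\,e_j$ and $F=\sum_j\sqrt{r_j}\,f_j$ generate a principal $\mathfrak{sl}(2)$. Put
$$ c=\exp\tfrac\pi4(E-F),\qquad w=c^2. $$
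The definitions and a computation in $\SL(2,\C)$ give
\begin{equation}\label{eq:c}
\sigma(c)=\theta(c)=c^{-1},\qquad c\in\exp(E)H_{>0}\Nb_\C,\qquad\exp(E)\in\Nb_\C w\Nb_\C.
\end{equation}
Since $\Ad(w)$ interchanges $E$ and $-F$, the element $w$ represents the longest Weyl group element $w_0$. Moreover, $\Ad(w)$ interchanges $e_j$ and $-f_{j'}$, where $\alpha_{j'}=-w_0\alpha_j$. Therefore the involution
$$ \theta'=\Ad(c)^{-1}\circ\theta\circ\Ad(c)=\Ad(w)^{\pm1}\circ\theta $$
satisfies
\begin{equation}\label{eq:thetaprime}
\theta'(e_j)=-e_{\gamma j},\qquad\theta'(f_j)=-f_{\gamma j},\qquad\text{where }\gamma j=(\delta j)'.
\end{equation}
We also write $\gamma$ for the restriction of $\theta'$ to $H_\C$. Put
$$ \fs=\fh_\R^{-\gamma},\qquad S=\exp\fs,\qquad T_\C=cH_\C^\gamma c^{-1},\qquad T_{>0}=cH_{>0}^\gamma c^{-1},\qquad T=T_\C\cap K. $$
Then $H_{>0}=H_{>0}^\gamma\times S$, and $T$ is a maximal torus of $K$. The group $G$ has a compact Cartan subgroup exactly when $S$ is trivial.

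\subsection{Totally positive elements}

Put $x_j(t)=\exp te_j$ and $y_j(t)=\exp tf_j$, and fix a reduced word $w_0=s_{j_1}\cdots s_{j_\ell}$. Let $N_{>0}$ be the set of all products
\begin{equation}\label{eq:param}
m=x_{j_1}(t_1)\cdots x_{j_\ell}(t_\ell)\qquad(t_1,\dots,t_\ell>0).
\end{equation}
Define $\Nb_{>0}$ in the same way with the $y_j$. Note that $\chi(m)=t_1+\dots+t_\ell$.

\begin{theorem}[{Lusztig \cite[\S2, 4.2 and 8.7]{Lus}}]\label{thm:lusztig}
\begin{enumerate}
\item The set $N_{>0}$ is a semigroup and is independent of the reduced word. It is open in the real form of $N_\C$ generated by the $x_j(\R)$, and \eqref{eq:param} is a diffeomorphism $\R_{>0}^\ell\to N_{>0}$.
\item The closure of $N_{>0}$ is the monoid generated by the $x_j(t)$ with $t\geq0$. It meets $\Bb w\Bb$ exactly in $N_{>0}$.
\item $N_{>0}\Bb=\Nb_{>0}\,w\Bb$.
\end{enumerate}
\end{theorem}

In particular, $N_{>0}$ is stable under $n\mapsto n^*$ and under conjugation by $H_{>0}$.

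For $m\in N_\C\cap\Bb w\Bb$, define $\bar m\in\Nb_\C$ and $\kappa(m)\in H_\C$ by
\begin{equation}\label{eq:kappa}
\bar m\,w\in m\,\kappa(m)\,\Nb_\C.
\end{equation}
By Theorem~\ref{thm:lusztig}~(3), the map $m\mapsto\bar m$ is a diffeomorphism $N_{>0}\to\Nb_{>0}$. Let $dn$ and $d\bar n$ be the invariant volume forms on $N_\C$ and $\Nb_\C$ given by a Chevalley basis. The roots $\beta_p=s_{j_\ell}\cdots s_{j_{p+1}}\alpha_{j_p}$, $1\leq p\leq\ell$, run through the positive roots.

\begin{lemma}\label{lem:kappa}
In the coordinates \eqref{eq:param},
$$ \kappa(m)=\prod_{p=1}^\ell\beta_p^\vee(t_p)\in H_{>0},\qquad\quad d\bar m=\pm\kappa(m)^{-\rho}\,\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_\ell}{t_\ell}. $$
\end{lemma}

\begin{proof}
With $\dot s_j=\exp\frac\pi2(e_j-f_j)$ we have
\begin{equation}\label{eq:sl2}
x_j(t)=y_j(1/t)\,\dot s_j\,\alpha_j^\vee(t)^{-1}y_j(1/t).
\end{equation}
Multiplying Bruhat cells along the reduced word gives $m\in\Nb_\C\,\dot w\prod_p\beta_p^\vee(t_p)^{-1}\Nb_\C$, where $\dot w=\dot s_{j_1}\cdots\dot s_{j_\ell}$. By the Lie product formula, \eqref{eq:c} and Theorem~\ref{thm:lusztig}~(2), we have $\exp E\in N_{>0}$. Taking $m=\exp E$ shows that $w\in\dot wH_{>0}$. Both $w$ and $\dot w$ lie in the compact form, so they are equal. This proves the first formula.

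For a Weyl group element $u$, let $\omega_u$ be the $\Nb_\C$-invariant volume form on $\Nb_\C u\Bb/\Bb$ given by the Chevalley basis. If $s_ju>u$, the map $(z,x)\mapsto y_j(z)\dot s_jx$ pulls $\omega_{s_ju}$ back to $\pm dz\wedge\omega_u$. The element $\alpha_j^\vee(t)^{-1}$ multiplies $\omega_u$ by $t^{\ip{\rho-u\rho}{\alpha_j^\vee}}$. By \eqref{eq:sl2}, the map $(t,x)\mapsto x_j(t)x$ therefore pulls $\omega_{s_ju}$ back to
$$ \pm\,t^{-\ip{\rho}{u^{-1}\alpha_j^\vee}}\,\frac{dt}t\wedge\omega_u. $$
The second formula follows by induction along the word.
\end{proof}

\section{The decomposition $N_\C AK_{>0}=N_\C\Nb_{>0}H_{>0}c$}\label{sec:decomp}

We first construct the cycle $Z_{>0}$. Then we show that two copies of it, together with $A$, fill out a totally positive cell.

\subsection{The positive cycle}

Let $\cB=G_\C/\Bb$, and identify $N_\C$ with the open cell by $n\mapsto n\Bb$. The involution $\theta$ acts on Borel subgroups, hence on $\cB$, by $\theta(g\Bb)=\theta(g)w\Bb$. It fixes $o=c\Bb$. The tangent space of the fixed point set is everywhere the image of $\fk_\C$, so the connected components of this set are $K_\C$-orbits. Let $Z=K_\C\cdot o$ and $d=\dim_\C Z$. The stabilizer $Q=K_\C\cap c\Bb c^{-1}$ is a Borel subgroup of $K_\C$ containing $T_\C$.

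The role of $P^+K_\C N_\C$ in \cite{FOO} is played by the open set $\cO=N_\C\Bb c^{-1}$. For $g\in\cO$ we define $n(g)\in N_\C$ and $h(g)\in H_\C$ by
\begin{equation}\label{eq:gauss}
gc\in n(g)\,h(g)\,\Nb_\C.
\end{equation}
Thus $g\cdot o=n(g)$. Since $\theta(N_{>0})=\Nb_{>0}$, Theorem~\ref{thm:lusztig}~(3) says that the action of $\theta$ on $\cB$ preserves $N_{>0}$. Its fixed point set there is
$$ Z_{>0}=\{n\in N_{>0}:\bar n=\theta(n)\}. $$

\begin{proposition}\label{prop:cycle}
\begin{enumerate}
\item $Z_{>0}$ is a connected orientable submanifold of $Z$ of real dimension $d$, and it contains $o$.
\item $Z_{>0}$ is closed and semialgebraic in $N_\C$. On it, every polynomial is bounded by a multiple of a power of $1+\chi$.
\item For $n\in Z_{>0}$ we have $\kappa(n)\in S$. If $k\in K_\C$ and $k\cdot o=n$, then $h(k)\in\kappa(n)^{1/2}H_\C^\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
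(1) We have $o=\exp E\in N_{>0}$. By Smith's theorem \cite[Chapter III]{Bre}, the fixed point set of an involution of $N_{>0}\simeq\R^\ell$ has the mod $2$ cohomology of a point. So the manifold $Z_{>0}$ is connected and orientable, and it lies in the component $Z$. The tangent space of $N_{>0}$ at a fixed point is a $\theta$-stable real form of the tangent space of $\cB$, which gives the dimension.

(2) Every $\theta$-fixed point $n\in N_\C$ lies in $\theta(n)w\Bb\subseteq\Bb w\Bb$. So $Z_{>0}$ is closed by Theorem~\ref{thm:lusztig}~(2). The other claims follow from \eqref{eq:param} and $0<t_p\leq\chi(n)$.

(3) Apply $\theta$ to $kc\in nh(k)\Nb_\C$ and multiply by $w$ on the right. Using \eqref{eq:kappa} we get
$$ kc\in\theta(n)\,w\,\gamma(h(k))\Nb_\C=n\,\kappa(n)\,\gamma(h(k))\Nb_\C. $$
Hence $\kappa(n)=h(k)\gamma(h(k))^{-1}$. Since $\kappa(n)\in H_{>0}$, both claims follow.
\end{proof}

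We fix an orientation of $Z_{>0}$. Part (3) provides an explicit lift of $Z_{>0}$ to $K_\C$. Indeed, it shows that $g_n=n\kappa(n)^{1/2}c^{-1}$ lies in $K_\C\cdot c\Nb_\C c^{-1}$. So $\theta(g_n)^{-1}g_n$ lies in the $\theta$-stable unipotent group $c\Nb_\C c^{-1}$ and is inverted by $\theta$. Taking the square root in that group, we put
\begin{equation}\label{eq:kn}
k_n=g_n\big(\theta(g_n)^{-1}g_n\big)^{-1/2}.
\end{equation}
Then $k_n\in K_\C$, $n(k_n)=n$ and $h(k_n)=\kappa(n)^{1/2}$. The matrix entries of $k_n$ are polynomials in those of $n$ and $\kappa(n)^{\pm1/2}$.

\begin{example}
For $\SL(n,\R)$, the cycle consists of the totally positive flags that coincide with their orthogonal flag for the form $\sum_j(-1)^jz_j^2$. For $\SU(n,n)$ and $\SU(n+1,n)$, it consists of the totally positive flags that are stable under reversing the order of the coordinates.
\end{example}

\subsection{Measures}\label{sec:measures}

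Let $\omega\neq0$ be a left-invariant holomorphic $d$-form on $K_\C$ whose value at $1$ is pulled back from the tangent space of $K_\C/Q$. The Borel subgroups $Q$ and $\sigma(Q)$ are opposite. So
$$ \omega_{K/T}=\omega\wedge\overline{\sigma^*\omega} $$
defines an invariant holomorphic volume form on $K_\C/T_\C$. We scale $\omega$ so that $|\omega_{K/T}|$ gives $K/T$ volume one.

Let $\omega_T$ be an invariant volume form on $H_\C^\gamma\simeq T_\C$ which gives $T$ volume one. Fix a Haar measure $ds$ on $S$, viewed as an invariant form, with mass one if $S$ is trivial. Let $\omega_G$ be the invariant volume form on $G_\C$ that equals $dn\wedge d\bar n\wedge\omega_T\wedge ds$ on $N_\C\Nb_\C H_\C$. We equip $G$ with $|\omega_G|$, $N$ with $|dn|$, and $N\backslash G$ with the quotient measure.

The invariant form $\omega_G/dn$ on $N_\C\backslash G_\C$ pulls back to $A\times K_\C$ as
\begin{equation}\label{eq:iwform}
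a^{-2\rho}\,da\wedge\omega_{K/T}\wedge\omega_T
\end{equation}
times a constant of modulus one, for a unique Haar measure $da$ on $A$. This holds on $A\times K$ by the Iwasawa integration formula, and on $A\times K_\C$ by holomorphy. The measure on $N\backslash G$ is thus $a^{-2\rho}da\,dk$, where $K$ has volume one.

\subsection{The decomposition}

Define
\begin{align*}
K_{>0}&=\{k\in K_\C\cap\cO\cap\sigma\cO:\ n(k),\,n(\sigma k)\in N_{>0},\ h(k)\in H_{>0}\},\\
X_{>0}&=N_\C\backslash N_\C\Nb_{>0}H_{>0}\,c.
\end{align*}
Every left $N_\C$-coset in $\cO\cap\sigma\cO$ has a unique representative $g=\bar mhc$ with $m\in N_\C\cap\Bb w\Bb$ and $h\in H_\C$. For this representative, \eqref{eq:c} and \eqref{eq:kappa} give
\begin{equation}\label{eq:coords}
n(g)=m,\qquad h(g)=\kappa(m)\,w_0(h),\qquad n(\sigma g)=1,\qquad h(\sigma g)=\sigma(h).
\end{equation}

\begin{theorem}\label{thm:iwasawa}
\begin{enumerate}
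\item The map $k\mapsto(n(k),n(\sigma k))$ identifies $K_{>0}/T_{>0}$ with $Z_{>0}\times Z_{>0}$.
\item The map $(a,k)\mapsto N_\C ak$ is a diffeomorphism $A\times K_{>0}\to X_{>0}$.
\item The form $\omega_{K/T}$ is positive on $Z_{>0}\times Z_{>0}$ for the product orientation. For non-negative or integrable functions $\Phi$ on $X_{>0}/T_{>0}$,
$$ \int_A\int_{K_{>0}/T_{>0}}\Phi(ak)\,\omega_{K/T}\;a^{-2\rho}da=\int_{\R_{>0}^\ell}\int_S\Phi(\bar msc)\,\kappa(m)^{-\rho}\,ds\prod_{p=1}^\ell\frac{dt_p}{t_p}. $$
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $n_1,n_2\in Z_{>0}$. The flags $n_1\Bb\in Z$ and $\sigma(n_2)\Bb\in\sigma(Z)$ are opposite, because $n_2^*n_1\in N_{>0}\subseteq\Bb w\Bb$. Their stabilizers in $K_\C$ are Borel subgroups whose intersection lies in a torus, so these are opposite as well. Hence there is $k\in K_\C$, unique modulo $T_\C$, with $k\cdot o=n_1$ and $\sigma(k)\cdot o=n_2$. By Proposition~\ref{prop:cycle}~(3) we can arrange that $h(k)\in H_{>0}$, and then $k$ is unique modulo $T_{>0}$.

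(2) On $\cO\cap\sigma\cO$ put $m(g)=n(\sigma g)^*n(g)$. This function is left $N_\C$-invariant, and $m(\sigma g)=m(g)^*$. By \eqref{eq:coords}, the set $X_{>0}$ is described by the conditions $m(g)\in N_{>0}$ and $h(g)\in H_{>0}$. Given the first condition, the second is equivalent to $h(\sigma g)\in H_{>0}$. It follows that $X_{>0}$ is $\sigma$-stable. It also follows that $AK_{>0}$ maps into $X_{>0}$, because $N_{>0}$ is a semigroup normalized by $A$.

If $g=nak\in N_\C AK_\C$, then $g\theta(g)^{-1}=na^2\theta(n)^{-1}$. So $n$, $a$ and $k$ are unique and depend smoothly on $g$.

It remains to prove surjectivity. Let $g=bc$ with $b\in\Nb_{>0}H_{>0}$. By \eqref{eq:thetaprime}, the element $\theta'(b)^{-1}$ also lies in the semigroup $\Nb_{>0}H_{>0}$. Using \eqref{eq:kappa} and Lemma~\ref{lem:kappa} we obtain
$$ y:=g\theta(g)^{-1}=b\,\theta'(b)^{-1}w\in\Nb_{>0}H_{>0}\,w\subseteq N_{>0}H_{>0}\Nb_\C. $$
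Since $\theta(y)=y^{-1}$, uniqueness of the Gauss decomposition forces $y=na^2\theta(n)^{-1}$ with $n\in N_{>0}$ and $a\in A$. Then $k=a^{-1}n^{-1}g$ lies in $K_\C$. By \eqref{eq:coords},
$$ h(k)=a^{-1}h(g)\in H_{>0},\qquad n(\sigma k)=a^{-1}n^*a\in N_{>0}. $$
The same argument applies to the coset $N_\C\sigma(g)=N_\C a\sigma(k)$, which lies in $X_{>0}$. By uniqueness it gives $n(k)\in N_{>0}$. Hence $k\in K_{>0}$.

(3) In the coordinates $\bar mhc$, the form $\omega_G/dn$ is $d\bar m\wedge\omega_T\wedge ds$, and $T_{>0}$ acts by translating $h$ by $w_0(H_{>0}^\gamma)=H^\gamma_{>0}$. Compare this with \eqref{eq:iwform} and divide by $\omega_T$. We find that $a^{-2\rho}da\wedge\omega_{K/T}$ and $d\bar m\wedge ds$ agree on $X_{>0}/T_{>0}$ up to a constant of modulus one. In particular, $\omega_{K/T}$ has constant phase on the connected manifold $Z_{>0}\times Z_{>0}$. At $1\in K_{>0}$, its value on two copies of an oriented frame $\xi$ of $Z_{>0}$ is $|\omega(\xi)|^2>0$. The integral formula now follows from Lemma~\ref{lem:kappa}.
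\end{proof}

\section{The fundamental series}\label{sec:series}

We recall the realization of the fundamental series by differential operators along $Z$. References are \cite{BB,HMSW} and \cite[Chapter XI]{KV}.

A \emph{parameter} is an element $\lambda=\lambda_0+i\nu\in\fh_\C^*$ with the following properties:
\begin{itemize}
\item $\lambda_0,\nu\in\fh_\R^*$ satisfy $\gamma\lambda_0=\lambda_0$ and $\gamma\nu=-\nu$, so that $\nu\in\fs^*$;
\item $\ip{\lambda_0}{\alpha^\vee}>0$ for all $\alpha>0$;
\item $\lambda_0$ restricts to the differential of a character of $H_\C^\gamma$.
\end{itemize}
Call a root of $T_\C$ in $K_\C$ positive if it does not occur in $Q$, and let $\rho_c$ be the half sum of these roots. Identifying $H_\C^\gamma$ with $T_\C$ by $c$, the weight $\mu=\lambda_0+\rho-2\rho_c$ is dominant. Let $(\tau,V)$ be the irreducible representation of $K$ with highest weight $\mu$, and let $v_\mu$ be a unit highest weight vector. Inner products are linear in the first variable.

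Call a holomorphic function $\Phi$ on a right $Q$-invariant open subset of $G_\C$ \emph{homogeneous} if it transforms on the right by $\lambda+\rho$ under $Q$ and under the Lie algebra of $c\Bb c^{-1}$. Its restriction to $K_\C$ is a local section of an algebraic line bundle $\mathcal L$ on $Z$. Right-invariant differential operators $D$ preserve homogeneity. Let $\cP^q$ be the sheaf on $Z$ of operators
\begin{equation}\label{eq:operators}
\Phi\mapsto\sum_r(D_r\Phi)|_{K_\C}\cdot\eta_r,
\end{equation}
where the sum is finite and the $\eta_r$ are algebraic sections of $\mathcal L^{-1}\otimes\Omega_Z^q$. These operators take homogeneous functions to $q$-forms on $Z$.

The cokernel of the exterior derivative $\cP^{d-1}\to\cP^d$ is the direct image of $\mathcal L^{-1}\otimes\Omega^d_Z$ under $Z\to\cB$ in the sense of twisted $\mathcal D$-modules. Let $I_\lambda$ be its space of global sections. For integral $\lambda$ this is the local cohomology $H_Z^{\ell-d}(\cB,\,\cdot\,)$ of the Borel--Weil line bundle with highest weight $\lambda-\rho$. The actions of $X\in\fg$ and $k\in K$ are induced by
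$$ (X\cdot P)(\Phi)=P\Big(\tfrac d{dt}\big|_{t=0}\Phi(e^{tX}\,\cdot\,)\Big),\qquad(k\cdot P)(\Phi)=(k^{-1})^*P\big(\Phi(k\,\cdot\,)\big). $$

For $v\in V$ put
\begin{equation}\label{eq:Pv}
P_v(\Phi)=\Phi(k)\,\ip{\tau(k)^{-1}v}{v_\mu}\,\omega\qquad(k\in K_\C).
\end{equation}
The three factors transform under $Q$ by $\lambda+\rho$, $-\mu$ and $-2\rho_c$. So their product descends to $Z$, and $P_v$ is a global section of $\cP^d$. It satisfies $k\cdot P_v=P_{\tau(k)v}$.

\begin{theorem}[Beilinson--Bernstein; Hecht--Mili\v ci\'c--Schmid--Wolf]\label{thm:BB}
The $(\fg,K)$-module $I_\lambda$ is irreducible. It is the Harish-Chandra module of a tempered representation $\pi_\lambda$ in the fundamental series with infinitesimal character $\lambda$. The map $v\mapsto[P_v]$ identifies $V$ with its lowest $K$-type. If $S$ is trivial, then $\pi_\lambda$ is the discrete series representation with Harish-Chandra parameter $\lambda$.
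\end{theorem}

\begin{remark}
There is one $\pi_\lambda$ in every $L$-packet of the fundamental series with regular $\lambda_0$. Each such packet has exactly one $\psi$-generic member (see \cite{Kos,Vog}). It will follow from Corollary~\ref{cor:nonzero} that this member is $\pi_\lambda$.
\end{remark}

\section{Whittaker models for the fundamental series}\label{sec:whittaker}

\subsection{From the kernel to Whittaker functions}

The character $h\mapsto h^{\lambda+\rho}$ of $H_\C^\gamma\times S$ extends holomorphically to an invariant neighborhood of this subgroup in $H_\C$. Following \cite{FOO}, we use the decomposition \eqref{eq:gauss} to define the kernel
\begin{equation}\label{eq:kernel}
\Psi_\lambda(g)=e^{-\chi(n(g))}\,h(g)^{\lambda+\rho}
\end{equation}
for those $g\in\cO$ for which $h(g)$ lies in this neighborhood. It is homogeneous, and it transforms by $\psi$ under $N$ on the left. By Proposition~\ref{prop:cycle}~(3), it is defined near $ak$ whenever $a\in A$, $k\in K_\C$ and $k\cdot o\in Z_{>0}$.

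Let $M$ be the space of global sections of $\cP^d$ generated by the $P_v$ under $U(\fg)$. It is $K$-stable, and it maps onto $I_\lambda$ by Theorem~\ref{thm:BB}. For $P\in M$ and $g=nak\in NAK$ put
\begin{equation}\label{eq:WP}
W_P(g)=\int_{k^{-1}Z_{>0}}P\big(\Psi_\lambda(g\,\cdot\,)\big)=\psi(n)\int_{Z_{>0}}(k\cdot P)\big(\Psi_\lambda(a\,\cdot\,)\big).
\end{equation}

\begin{theorem}\label{thm:formula}
The integrals \eqref{eq:WP} converge absolutely. The map $P\mapsto W_P$ descends to a $(\fg,K)$-map $v\mapsto W_{\lambda,v}$ from $I_\lambda$ to the Whittaker functions of moderate growth. On $V$ it is given by the formula in Theorem~\ref{thm:B}.
\end{theorem}

\begin{proof}
\emph{Convergence.} If $D$ is a right-invariant differential operator, then $D\Psi_\lambda/\Psi_\lambda$ is a regular function on $\cO$ that is right-invariant under $c\Bb c^{-1}$. So it is a polynomial in $n(g)$. Since $\kappa(n)\in S$ for $n\in Z_{>0}$, we also have
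\begin{equation}\label{eq:onZ}
\Psi_\lambda(ak_n)=a^{\lambda+\rho}\,e^{-\chi(ana^{-1})}\,\kappa(n)^{i\nu/2}.
\end{equation}
By \eqref{eq:param}, $\chi(ana^{-1})\geq\varepsilon(a)\chi(n)$, where $\varepsilon(a)=\min_ja^{\alpha_j}$.

Let $P$ be any section of $\cP^q$ over the affine variety $Z^\circ=Z\cap N_\C$, written in the form \eqref{eq:operators}. Trivialize $\mathcal L$ over $Z_{>0}$ by $n\mapsto k_n$, and use a Euclidean metric in exponential coordinates on $N_\C$. The norms of the $\eta_r$ are then continuous semialgebraic functions on a closed semialgebraic set, so they grow polynomially. By Proposition~\ref{prop:cycle}~(2),
\begin{equation}\label{eq:bound}
\big|P(\Psi_\lambda(a\,\cdot\,))\big|\leq C\|a\|^L(1+\chi)^L\,e^{-\varepsilon(a)\chi}\qquad\text{on }Z_{>0},
\end{equation}
for some $C$ and $L$, where $\|a\|$ is the operator norm of $\Ad(a)$. Since $Z_{>0}$ is semialgebraic, the volume of $Z_{>0}\cap\{\chi\leq R\}$ grows polynomially in $R$. This proves absolute convergence and moderate growth. The formula in Theorem~\ref{thm:B} follows from \eqref{eq:Pv} and \eqref{eq:onZ}.

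The exterior derivative of a section of $\cP^{d-1}$ is a section of $\cP^d$. So \eqref{eq:bound} and Stokes' theorem, applied with cut-off functions of $\chi/R$, also give
\begin{equation}\label{eq:stokes}
\int_{Z_{>0}}d\big(P'(\Psi_\lambda(a\,\cdot\,))\big)=0\qquad\text{for all }P'\in\cP^{d-1}(Z^\circ).
\end{equation}

\emph{Descent to $I_\lambda$.} Suppose that $P\in M$ maps to zero in $I_\lambda$. Then so does $k\cdot P$ for every $k\in K$. Since $Z^\circ$ is affine and the sheaves are quasi-coherent $\mathcal D$-modules, $k\cdot P=d\circ P'$ on $Z^\circ$ for some $P'\in\cP^{d-1}(Z^\circ)$. Hence $W_P=0$ by \eqref{eq:stokes}.

\emph{Equivariance.} The behavior under $N$ and $K$ is clear from \eqref{eq:WP}. Let $X\in\fg$. By $K$-equivariance it suffices to differentiate at $g\in NA$. Let $k(t)$ be the $K$-component of $ge^{tX}$, and put $\eta_t=P(\Psi_\lambda(ge^{tX}\,\cdot\,))$. Then
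$$ W_P(ge^{tX})=\int_{Z_{>0}}(k(t)^{-1})^*\eta_t. $$
The second expression in \eqref{eq:WP} shows that the integrand and its $t$-derivatives satisfy bounds like \eqref{eq:bound}, locally uniformly in $t$. So we may differentiate under the integral. At $t=0$ the derivative of the integrand is
$$ (X\cdot P)\big(\Psi_\lambda(g\,\cdot\,)\big)+d(\iota_Y\eta_0), $$
where $Y$ is the vector field on $Z$ induced by $-k'(0)\in\fk$. Here we used Cartan's formula and the fact that a holomorphic form of top degree is closed. The second term integrates to zero by \eqref{eq:stokes}. Thus the right derivative of $W_P$ along $X$ is $W_{X\cdot P}$.
\end{proof}

\subsection{Products of Whittaker functions}

Fix an orthonormal basis $(v_j)$ of $V$. Let $\lambda=\lambda_0+i\nu$ and $\lambda'=\lambda_0+i\nu'$ be parameters with the same real part.

\begin{proposition}\label{prop:product}
For $a\in A$,
$$ \sum_jW_{\lambda,v_j}(a)\,\overline{W_{\lambda',v_j}(a)}=\int_{K_{>0}/T_{>0}}\Phi(ak)\,\omega_{K/T}, $$
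where $\Phi$ is the function on $X_{>0}/T_{>0}$ given by
$$ \Phi(\bar msc)=e^{-\chi(m)}\,\kappa(m)^{\lambda+\rho}\,\sigma(s)^{i(\nu-\nu')}\qquad(m\in N_{>0},\ s\in S). $$
\end{proposition}

\begin{proof}
The left side is an integral over $Z_{>0}\times Z_{>0}$. By Theorem~\ref{thm:iwasawa}~(1), we may represent the two points by $k$ and $\sigma(k)$ with $k\in K_{>0}$. The adjoint of $\tau(\sigma k)^{-1}$ is $\tau(k)$, so
$$ \sum_j\ip{\tau(k)^{-1}v_j}{v_\mu}\,\overline{\ip{\tau(\sigma k)^{-1}v_j}{v_\mu}}=\ip{\tau(k)^{-1}\tau(k)v_\mu}{v_\mu}=1. $$
By \eqref{eq:Pv}, the formula therefore holds with $\Phi(g)=\Psi_\lambda(g)\overline{\Psi_{\lambda'}(\sigma g)}$.

This function is left $N_\C$-invariant, since $\overline{\chi(\sigma n)}=-\chi(n)$. For $g=\bar mhc$ with $h\in H_{>0}$, equation \eqref{eq:coords} gives
$$ \Phi(g)=e^{-\chi(m)}\,\kappa(m)^{\lambda+\rho}\,w_0(h)^{\lambda+\rho}\,\sigma(h)^{\overline{\lambda'}+\rho}. $$
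Finally, $w_0(h)=\gamma(\sigma h)^{-1}$ and $\gamma(\lambda+\rho)=\overline\lambda+\rho$. So the last two factors multiply to $\sigma(h)^{i(\nu-\nu')}$.
\end{proof}

\subsection{The Plancherel normalization}

Let $d\nu$ be the Haar measure on $\fs^*$ dual to $ds$. For $f\in C_c^\infty(\fs^*)$ and $v\in V$, form the wave packet
$$ W_{f,v}=\int_{\fs^*}f(\nu)\,W_{\lambda_0+i\nu,v}\,d\nu. $$
If $S$ is trivial, this is just $f(0)W_{\lambda_0,v}$. Put
$$ \Gamma_G(\lambda)=\prod_{\alpha>0}\Gamma(\ip{\lambda}{\alpha^\vee}). $$
This number is positive, because $\gamma$ permutes the positive roots and $\gamma\lambda=\overline\lambda$.

\begin{theorem}\label{thm:norm}
For every parameter $\lambda=\lambda_0+i\nu$ and every $f\in C_c^\infty(\fs^*)$,
\begin{equation}\label{eq:orth}
\int_A\sum_jW_{\lambda,v_j}(a)\,\overline{W_{f,v_j}(a)}\;a^{-2\rho}da=\Gamma_G(\lambda)\,\overline{f(\nu)}.
\end{equation}
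Consequently, for $v\in V$,
$$ \int_{N\backslash G}|W_{f,v}(g)|^2\,dg=\frac{\|v\|^2}{\dim\tau}\int_{\fs^*}|f(\nu)|^2\,\Gamma_G(\lambda_0+i\nu)\,d\nu. $$
\end{theorem}

\begin{proof}
Integrate Proposition~\ref{prop:product} against $\overline{f(\nu')}\,d\nu'$ and apply Theorem~\ref{thm:iwasawa}~(3). By Lemma~\ref{lem:kappa}, the left side of \eqref{eq:orth} becomes
$$ \prod_{p=1}^\ell\int_0^\infty e^{-t_p}\,t_p^{\ip{\lambda}{\beta_p^\vee}}\,\frac{dt_p}{t_p}\;\cdot\int_S\Big(\int_{\fs^*}\overline{f(\nu')}\,\sigma(s)^{i(\nu-\nu')}\,d\nu'\Big)ds. $$
The inner integral is a Schwartz function of $\log s$, and $\lambda_0$ is strictly dominant. So the integrals over $t$ and $s$ converge absolutely, uniformly in $\nu$, which justifies the use of Theorem~\ref{thm:iwasawa}~(3). The first factor is $\Gamma_G(\lambda)$. The second is $\overline{f(\nu)}$ by Fourier inversion, since $\sigma$ restricts to an involution of $S$.

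Now integrate \eqref{eq:orth} against $f(\nu)\,d\nu$, and use Schur's relation
$$ \int_K|W_{f,v}(ak)|^2\,dk=\frac{\|v\|^2}{\dim\tau}\sum_j|W_{f,v_j}(a)|^2. $$
This gives the second formula.
\end{proof}

\begin{corollary}\label{cor:nonzero}
For every parameter $\lambda$, the map $v\mapsto W_{\lambda,v}$ is non-zero, and hence it is the Whittaker model of $\pi_\lambda$. If $\nu=0$, then $\sum_j|W_{\lambda,v_j}(g)|^2>0$ for all $g\in G$.
\end{corollary}

\begin{proof}
The first claim follows from \eqref{eq:orth} and multiplicity one. The sum in the second claim depends only on the $A$-component of $g$. By Proposition~\ref{prop:product} and Theorem~\ref{thm:iwasawa}~(3), it is the integral of a positive function against a positive form.
\end{proof}

This completes the proof of Theorem~\ref{thm:B}.

\subsection{Whittaker periods of the discrete series}

Assume now that $S$ is trivial, and normalize the invariant inner product on $I_\lambda$ so that it extends the one on $V$. By Theorem~\ref{thm:norm}, the functions $W_{\lambda,v}$ with $v\in V$ lie in $L^2(N\backslash G,\psi)$. They are $K$-finite and have an infinitesimal character, so they are smooth vectors. Since $I_\lambda$ is irreducible, it follows that
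\begin{equation}\label{eq:norm}
\|W_{\lambda,v}\|^2=\frac{\Gamma_G(\lambda)}{\dim\tau}\,\|v\|^2\qquad(v\in I_\lambda).
\end{equation}
This is the first formula of Theorem~\ref{thm:C}.

For the second formula we need Harish-Chandra's formal degree. If an invariant volume form on $G_\C$ gives the compact real form volume one, then the formal degree of $\pi_\lambda$ for the induced measure on $G$ is $\prod_{\alpha>0}\ip{\lambda}{\alpha^\vee}/\ip{\rho}{\alpha^\vee}$; see \cite{AS}. The form $\omega_G$ gives the compact form the volume $\prod_{\alpha>0}2\pi/\ip{\rho}{\alpha^\vee}$. For our measure the formal degree is therefore
\begin{equation}\label{eq:degree}
d_\lambda=\prod_{\alpha>0}\frac{\ip{\lambda}{\alpha^\vee}}{2\pi}.
\end{equation}

\begin{corollary}\label{cor:period}
For $v,v'\in I_\lambda$,
$$ \int_N\ip{\pi_\lambda(n)v}{v'}\,\overline{\psi(n)}\,dn=\dim\tau\cdot\prod_{\alpha>0}\frac{2\pi}{\ip{\lambda}{\alpha^\vee}!}\cdot W_{\lambda,v}(1)\overline{W_{\lambda,v'}(1)}. $$
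\end{corollary}

\begin{proof}
We use the standard unfolding argument. For $\phi$ in Harish-Chandra's Schwartz space and every $L$ one has
$$ \int_N|\phi(nak)|\,dn\leq C_L(\phi)\,a^\rho(1+|\log a|)^{-L} $$
with a continuous seminorm $C_L$; see \cite[Section 7.2]{Wal}. So $\phi^\psi(g)=\int_N\phi(ng)\overline{\psi(n)}\,dn$ is a square-integrable Whittaker function of moderate growth, and
$$ \ip{W_{\lambda,v}}{\phi^\psi}=\int_G\overline{\phi(g)}\,W_{\lambda,v}(g)\,dg=W_{\lambda,\pi_\lambda(\overline\phi)v}(1). $$
The last equality is clear for compactly supported $\phi$, and both of its sides are continuous in $\phi$.

Take $\phi(g)=\ip{\pi_\lambda(g)v}{v'}$, which is a Schwartz function. By multiplicity one, $\phi^\psi=C(v')W_{\lambda,v}$ for a scalar $C(v')$. By Schur orthogonality, $\pi_\lambda(\overline\phi)v=d_\lambda^{-1}\|v\|^2v'$. Together with \eqref{eq:norm} this gives
$$ C(v')=\frac{\dim\tau}{d_\lambda\,\Gamma_G(\lambda)}\,\overline{W_{\lambda,v'}(1)}. $$
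Insert \eqref{eq:degree} and evaluate $\phi^\psi$ at $g=1$.
\end{proof}

\begin{example}[The case $G=\SL(2,\R)$]
Here $Z$ is a point, and the Whittaker function is the kernel itself, as in \cite{FOO}. For the discrete series of weight $k$ and $y=a^\alpha$ we get $W_{\lambda,v_\mu}(a)=(2y)^{k/2}e^{-y}$. Corollary~\ref{cor:period} reduces to the classical identity
$$ \int_\R(1+ix/2)^{-k}e^{ix}\,dx=\frac{2\pi}{(k-1)!}\,2^ke^{-2}. $$
\end{example}

\begin{example}[The case $G=\SU(2,1)$]
The flag of a unipotent upper triangular matrix $n$ is spanned by its last columns. Requiring it to be stable under reversal of the coordinates gives
$$ Z_{>0}=\left\{\begin{pmatrix}1&x&1\\0&1&2/x\\0&0&1\end{pmatrix}:x>0\right\}. $$
If $v$ is a weight vector for $H_\C\cap K_\C$, the algebraic part of the integrand in Theorem~\ref{thm:B} is a multiple of $x^j\,dx/x$ for some integer $j$. With $y=a^{\alpha_1}$, the function $W_{\lambda,v}(a)$ is then a multiple of
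$$ a^{\lambda+\rho}\int_0^\infty e^{-y(x+2/x)}\,x^j\,\frac{dx}x=2^{1+j/2}\,a^{\lambda+\rho}K_j(2\sqrt2\,y). $$
This recovers the Bessel functions found in \cite{KO}.
\end{example}

\end{document}
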